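# Submodular Matching Is Harder Than a Single Matroid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assigning migrants to localities in the presence of competition leads to maximizing a monotone submodular function over bipartite matchings. Under a single matroid constraint, the optimal approximation ratio is $1-1/\mathrm e$. We prove that this ratio cannot be attained for matchings. Specifically, there is a constant $\delta>0$ such that a $(1-1/\mathrm e-\delta)$-approximation in bipartite multigraphs with $m$ edges requires $2^{\Omega(\sqrt m)}$ value queries, even when degrees are bounded. For explicitly given objectives, the same ratio is impossible in polynomial time unless $\mathrm{NP}=\mathrm{RP}$. The proof rests on an obstruction to rounding: in a random cubic graph, every matching that mixes three given perfect matchings in prescribed proportions correlates them positively.

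## 1 Introduction

Where a migrant is placed affects whether she finds work, and also whether others do. Gölz and Procaccia (2019) model this competition by a monotone submodular objective. Each migrant is placed at most once and each locality has a quota, so the constraint is the intersection of two partition matroids. Their greedy algorithm guarantees about a third of the optimal employment.

How much can an efficient algorithm guarantee? For either matroid alone, the answer is $1-1/\mathrm e$ (Nemhauser and Wolsey 1978; Călinescu et al. 2011). For both together, the best published ratio remains the $1/2-\epsilon$ of Lee, Sviridenko, and Vondrák (2010). As far as we know, the best published impossibility bound is still the one inherited from a cardinality constraint.

There are reasons to expect that $1-1/\mathrm e$ is the answer. The continuous greedy algorithm achieves it fractionally, the matching polytope is integral, and two matchings can be recombined freely along their alternating cycles. We show that this expectation is false.

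### 1.1 Our Approach and Results

In Section 3, we state our main results. They rule out a ratio of $1-1/\mathrm e-\delta$ for bipartite matchings, both in the value oracle model and for explicit objectives. All quotas in our instances equal one, and the algorithm knows the graph. As is usual for two partition matroids, edges may be parallel: a locality may offer a migrant several alternative placements.

Section 4 contains the core of the proof. We construct a cubic bipartite graph from three perfect matchings, and penalize certain pairs of edges from different ones. None of the three matchings pays any penalty. Yet every matching that combines them in proportions $(1-2p,p,p)$ pays strictly more than independent sampling does.

In Section 5, we turn this excess into a submodular objective. It hides one of the three matchings in each of many copies of the graph. An algorithm that cannot find them must hedge in each copy, and so it pays the excess.

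### 1.2 Related Work

The ratio $1/2-\epsilon$ extends to 2-exchange systems (Feldman et al. 2011), to which our lower bound also applies. Recent improvements concern large numbers of matroids (Feldman and Ward 2026; Singer and Thiery 2026). Inamdar (2026) obtains $1-1/\mathrm e-\epsilon$ for matroid intersections in time that is fixed-parameter tractable in the solution size. Our result shows that this cannot be made polynomial, even for matchings.

Stronger lower bounds are known when the matching must be perfect (Chekuri et al. 2026) and when memory is restricted (Feldman et al. 2022). We impose neither restriction.

Dependent rounding of bipartite matchings gives negative correlation at each vertex (Gandhi et al. 2006), and can give concentration for linear functions (Chekuri, Vondrák, and Zenklusen 2011). Section 4 limits the correlations that can accompany such concentration.

We borrow three general ideas. First-moment bounds for structures in random regular graphs go back to Bollobás (1981); see also Backhausz and Szegedy (2018). Hiding an optimum from balanced queries, and smoothing over many scales, come from the symmetry gap method (Mirrokni, Schapira, and Vondrák 2008; Vondrák 2013). The use of list decoding to make such instances explicit is due to Dobzinski and Vondrák (2012).

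## 2 Preliminaries

For a set function $f$, let $f(e\mid S)=f(S\cup\{e\})-f(S)$ for $e\notin S$. The function is *monotone* if these marginals are nonnegative, *submodular* if they are nonincreasing in $S$, and *supermodular* if they are nondecreasing in $S$. We write $t_+=\max(t,0)$.

An instance of *submodular matching* consists of a bipartite multigraph and a monotone submodular function $f$ on its edge sets, with $f(\emptyset)=0$. A *value query* returns $f(S)$ for any edge set $S$, feasible or not. An $\alpha$-approximation algorithm returns a matching whose expected value is at least $\alpha$ times the maximum over matchings.

A *check* on strings $z\in[q]^n$ is a sequence of functions $\mu_1,\dots,\mu_n:[q]\to[0,1]$. The string $z$ *passes* with tolerance $\tau$ if $\frac1n\sum_i\mu_i(z_i)$ exceeds its mean over all strings by at most $\tau$. By Hoeffding's inequality, a uniformly random string fails with probability at most $\exp(-2\tau^2n)$.

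## 3 Hardness Results

**Theorem 3.1.** *There is a constant $\delta>0$ such that every randomized $(1-1/\mathrm e-\delta)$-approximation algorithm for submodular matching makes $2^{\Omega(\sqrt m)}$ value queries in the worst case on bipartite multigraphs with at most $m$ edges. This holds even if the maximum degree is bounded by a suitable constant.*

The barrier persists when the algorithm can inspect the objective.

**Theorem 3.2.** *Unless $\mathrm{NP}=\mathrm{RP}$, there is no randomized polynomial-time $(1-1/\mathrm e-\delta)$-approximation algorithm for submodular matching, even if $f$ is given by a program that evaluates it to any requested precision in polynomial time.*

Both theorems follow from one construction, which occupies Sections 4 and 5.

**Lemma 3.3.** *There are constants $\delta,\tau>0$ and a power of two $q$ with the following property. Given $n$, one can sample in polynomial time a $3q$-regular bipartite multigraph with $3qn^2$ edges, together with set functions $\bar f$ and $f_z$ for $z\in[q]^n$, such that with probability tending to one:*

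1. *Each $f_z$ is monotone and submodular, takes values in $[0,1]$, vanishes at $\emptyset$, and is at least $1-2\delta$ on some matching.*
2. *Every matching $M$ has $\bar f(M)\le 1-1/\mathrm e-4\delta$.*
3. *From any edge set $S$, one can compute $3n+1$ checks in polynomial time such that $f_z(S)=\bar f(S)$ for every $z$ that passes them with tolerance $\tau$.*

*Both $\bar f$ and, given $z$, $f_z$ can be evaluated to any precision in polynomial time.*

*Proof of Theorem 3.1.* Fix an outcome of Lemma 3.3 with all three properties, and draw $z$ uniformly. On $f_z$, the algorithm returns a matching $M$ of expected value at least $1-1/\mathrm e-3\delta$. By Properties 1 and 2, $f_z(M)\ne\bar f(M)$ with probability at least $\delta$.

Suppose that the algorithm makes at most $k$ queries. Fix its random choices and run it on $\bar f$ for at most $k$ queries. Its queries and output in this run do not depend on $z$. If $f_z$ and $\bar f$ agree on all these sets, then the run on $f_z$ is identical and $f_z(M)=\bar f(M)$. Hence
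$$\delta\le (k+1)(3n+1)\exp(-2\tau^2n),$$
which gives $k=2^{\Omega(n)}$. ∎

The proof of Theorem 3.2 appears in Appendix B.

## 4 A Barrier to Rounding

Let $\pi$ be a uniformly random permutation of $\mathbb Z_n$, and call the elements of $V=\{(i,\pi(i))\}\subseteq\mathbb Z_n^2$ *points*. For $c\in\{1,2\}$, let $\bar c=3-c$, and let $g_c(v)$ be the point whose $c$-th coordinate is $v_c+1$.

The bipartite multigraph $\Gamma$ has a left and a right copy of $V$. The left copy of $v$ is joined to the right copies of $v$, $g_1(v)$, and $g_2(v)$ by edges of colors $0$, $1$, and $2$. Each color class $E_c$ is a perfect matching. For a small $p>0$, set
$$(x_0,x_1,x_2)=(1-2p,\,p,\,p).$$
For a matching $M$, let $y_c=|M\cap E_c|/n$.

A *test* is a bijection $\varphi:E_c\to E_d$ with $c\neq d$. Its *score* on $M$ is
$$\frac{|\{e\in M\cap E_c:\varphi(e)\in M\}|}{n\,x_c\,x_d}.$$
A color class has score $0$. If every edge of color $c$ is sampled independently with probability $x_c$, the expected score is $1$.

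**Theorem 4.1.** *For every sufficiently small $p$, there are $\gamma\in(0,1]$ and a convex combination $Z$ of finitely many scores such that the following holds with probability tending to one as $n\to\infty$. Every matching $M$ of $\Gamma$ with $|y_c-x_c|\le p^3$ for all $c$ satisfies*
$$Z(M)\ge1+\gamma.$$
*The weights and colors of the tests depend only on $p$, and the tests are efficiently computable from $\pi$.*

The edges of colors 1 and 2 in $M$ form paths that run along the two coordinates and occasionally turn. A path in one direction blocks paths in the other, which leaves too many nearby edges of color 0. We show that the only affordable remedy is to gather paths into dense bundles, with almost every straight segment passing through one. But bundles have such short descriptions that the segments through them are placed essentially at random. They are then too far apart to be joined.

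### 4.1 Properties of a Random Permutation

Set $\lambda=\ln(1/p)$, $L=\lceil\lambda^2\rceil$, and $\xi=10^{-5}$. In this section and in Appendix A, asymptotic notation refers to $p\to0$. It is uniform in all other quantities, provided that $n$ is large in terms of $p$. Intervals in $\mathbb Z_n$ are cyclic. Two distinct points are *$c$-close* if their $c$-th coordinates are at distance at most $L$.

For each small fixed $p$, the next three lemmas hold with probability tending to one as $n\to\infty$. Their proofs are counting arguments, given in Appendix A.

**Lemma 4.2.** *Let $A_1,A_2\subseteq\mathbb Z_n$ consist of $k$ intervals in total, with $|A_1|+|A_2|\le L^2pn$. Consider a rooted forest on a subset of $V$, without isolated nodes. Suppose that each node $v$ has some $c$ such that $v_c\in A_c$ and, unless $v$ is a root, $v$ is $\bar c$-close to its parent. If there are $m$ non-roots, and $r$ roots outside $A_1\times A_2$, then*
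$$(1-o(1))\,m-r\le k+o(k+p^2n).$$

**Lemma 4.3.** *Let $A\subseteq\mathbb Z_n$ consist of $k$ intervals, with $|A|\le(p+p^3)n$, and let $c\in\{1,2\}$. Among the points with $c$-th coordinate in $A$, any family of disjoint $\bar c$-close pairs has at most $L\,(p^2n+o(k+p^2n))$ members.*

**Lemma 4.4.** *Let $T\in[1.8p^2n,\,3pn]$ be an integer, $k=\lceil(1/2-4\xi)T\rceil$, and $c\in\{1,2\}$. Let $D_1,D_2\subseteq\mathbb Z_n$ be unions of altogether at most $(1+2\xi)T/(L+1)$ intervals of length $L+1$. Then there are no $k$ triples $(u,v,w)$, formed from $3k$ distinct points, that all satisfy $u_{\bar c}\in D_{\bar c}$ and $w_c\in D_c$ and for which*
$$\sum_{(u,v,w)}\big[(v_c-u_c)+(w_{\bar c}-v_{\bar c})\big]\le1.01\,pn,$$
*where each difference is represented in $\{1,\dots,n-1\}$.*

### 4.2 Proof of Theorem 4.1

Let $\mathrm{out}_c(v)$ and $\mathrm{in}_c(v)$ indicate that $M$ has an edge of color $c$ at the left and right copy of $v$, respectively. Define the *window* $W_c(v)=\{g_c^{-j}(v):1\le j\le L\}$. With sums ranging over $c\in\{1,2\}$ and $v\in V$, set
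$$
\begin{aligned}
T&=\sum_{c,v}\mathrm{in}_c(v)\,\mathrm{out}_{\bar c}(v),\\
U&=\frac1L\sum_{c,v}\mathrm{in}_c(v)\sum_{u\in W_{\bar c}(v)}\mathrm{in}_0(u),\\
R&=\frac1L\sum_{c,v}\mathrm{out}_c(v)\sum_{u\in W_{\bar c}(v)}\big(\mathrm{in}_{\bar c}(u)+\mathrm{out}_{\bar c}(u)\big).
\end{aligned}
$$
These are nonnegative combinations of scores. Under independent sampling, their means are $2p^2n$, $2p(1-2p)n$, and $4p^2n$. We will prove that
$$7U+R+(5-0.99\xi^2)\,T\ \ge\ (14p-14p^2-1.82\,\xi^2p^2)\,n.\tag{1}$$
Under independent sampling, the left side has the strictly smaller mean $(14p-14p^2-1.98\,\xi^2p^2)\,n$. Dividing the left side by this mean gives the required $Z$.

**Terminology.** Write $a\lesssim b$ for $a\le b+o(T+p^2n)$. A point is a *defect* if one of its copies is unmatched. There are at most $6p^3n$ defects, so only $o(p^2n)$ points are defects or close to one. Every point that is not a defect is of one of three kinds:

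- *idle*, if $\mathrm{in}_0=\mathrm{out}_0=1$;
- *$c$-straight*, if $\mathrm{in}_c=\mathrm{out}_c=1$ for $c\in\{1,2\}$;
- a *$c$-turn*, if $\mathrm{in}_c=\mathrm{out}_{\bar c}=1$ for $c\in\{1,2\}$.

Thus $T\le3pn$ is the number of turns. A *$c$-segment* is a maximal sequence $v,g_c(v),\dots,g_c^j(v)$, with $j\ge1$, whose consecutive points are joined by color-$c$ edges of $M$. It starts at a $\bar c$-turn or a defect, and ends at a $c$-turn or a defect. Each turn ends one segment and starts another. Up to $O(p^3n)$, there are therefore $T/2$ turns of each type and $T/2$ segments of each color.

If $v$ is $c$-straight or a $c$-turn, let $a(v)$ be the fraction of $W_{\bar c}(v)$ that is $c$-straight. Let $b(v)$ be the fraction that lies on $\bar c$-segments. Then $a(v)+b(v)\le1$. If $b(v)>0$, the window contains the end of a $\bar c$-segment, which is a $\bar c$-turn or a defect.

Set $X=(y_1+y_2)n-U-2p^2n$. Since $(y_1+y_2)n-U$ counts the points of these windows that are not idle, with weight $1/L$ each,
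$$X+2p^2n\lesssim\sum_{v\text{ straight or a turn}}\big(a(v)+b(v)\big).\tag{2}$$

A *cluster* is a connected component of the $c$-straight points under $\bar c$-closeness, for either $c$. It is *anchored* if one of its points is $\bar c$-close to a turn, and *free* otherwise. A cluster of size $j$ has weight $j$ if it is anchored, and $(j-2)_+$ if it is free. Let $m^*$ be the total weight of the clusters.

A turn is *crowded* if it is 1-close or 2-close to a turn of the other type. Let $\kappa$ be the number of crowded turns, and let $G$ be the number of turns with $b(v)>0$. By the observation about $b(v)$, we have $G\lesssim\kappa$.

**Step 1: There are few coincidences.** We claim that
$$m^*+G+\kappa/2\lesssim T.\tag{3}$$
Extend every $c$-segment forward by $L$ points, and let $A_c$ be the set of $c$-th coordinates covered. Then $|A_1|+|A_2|\le L^2pn$. Each turn counted by $G$ starts a segment inside the extension of the preceding one. Hence $A_1$ and $A_2$ consist of $k\lesssim T-G$ intervals. All turns lie in $A_1\times A_2$.

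Build a forest as follows. Choose a type that accounts for at least $\kappa/2$ crowded turns, and give each of these a close turn of the other type as its parent. Take a spanning tree of each anchored cluster, and attach it below a turn that anchors it. Finally, add a rooted spanning tree of each free cluster of size at least three.

Only the trees of this last kind can have roots outside $A_1\times A_2$. In the notation of Lemma 4.2, it follows that $r\le m/2$ and $m-r\ge m^*+\kappa/2$. The lemma first gives $m=O(T+p^2n)$, and then $m-r\lesssim k$. This proves (3). Note also that at most $3m^*\lesssim3T$ points lie in clusters of size at least three.

**Step 2: Bounding $X$.** Let $\sigma$ be the sum of $a(v)$ over clusters of size at least three. Let $\beta$ be the sum of $b(v)$ over all straight points. We first bound the remaining terms of (2).

A cluster of size one contributes nothing to $\sum a(v)$, and a cluster of size two contributes $1/L$. For each $c$, apply Lemma 4.3 to the set of $c$-th coordinates of the $c$-straight points. It shows that these contributions total $\lesssim2p^2n$.

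Turns with $b(v)>0$ contribute at most $G$. The $c$-turns with $b(v)=0$ have pairwise disjoint windows, because these windows contain no turns. The $c$-straight points of one window lie in a single cluster. So these turns contribute at most $(2T+3m^*)/L\lesssim0$. Altogether,
$$X\lesssim\sigma+\beta+G.\tag{4}$$

An anchored cluster contributes at most its weight to $\sigma+\beta$. On a free cluster, $b$ vanishes except close to defects. If such a cluster has size $j\ge3$, its contribution to $\sigma$ is at most $\min(j,j^2/L)\le(1+o(1))(j-2)$. Thus $\sigma+\beta\lesssim m^*$, and (3) and (4) give
$$\sigma\lesssim T,\qquad\kappa\lesssim2(T-X).\tag{5}$$

Next, each straight point $v$ contributes at least $b(v)$ to $R$. If a $\bar c$-turn $v$ is neither crowded nor close to a defect, then all of $W_{\bar c}(v)$ is $\bar c$-straight, and $v$ contributes $2$. Hence $\beta+2(T-\kappa)\lesssim R$. With (4) and $G\lesssim\kappa$, this yields $X\lesssim\sigma+R-2T+3\kappa$. By (5),
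$$7X\lesssim\sigma+R+4T.\tag{6}$$

**Step 3: The bound $\sigma\lesssim T$ is not tight.** We claim that $\sigma\le(1-\xi^2)T$ whenever $T\ge1.8p^2n$. Suppose otherwise. All error terms are then $o(T)$.

Call a cluster *big* if its size is at least $\sqrt L$. By (3), big clusters contain at most $(1+o(1))T$ points. The other clusters contribute at most $3m^*/\sqrt L=o(T)$ to $\sigma$. So big clusters contain at least $(1-\xi^2-o(1))T$ points, and the sum of $1-a(v)$ over these points is at most $(\xi^2+o(1))T$.

Call a straight point a *seed* if $a(v)\ge1-\xi$. Every seed lies in a big cluster. By Markov's inequality, there are at least $(1-2\xi)T$ seeds.

We cover the $c$-straight seeds by disjoint *bundles* of the form $\{v\}\cup W_{\bar c}(v)$, where $v$ is a $c$-straight seed. To do so, cut the cycle of $g_{\bar c}$ just before $L$ consecutive points that are not $c$-straight. Such points exist because $Ly_c<1$. Then repeatedly take the last uncovered seed as $v$.

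Each such bundle contains at least $(1-\xi)(L+1)$ points of a big cluster of $c$-straight points. Over both colors, there are thus at most $(1+2\xi)T/(L+1)$ bundles. Let $D_{\bar c}$ be the set of $\bar c$-th coordinates of the bundles for color $c$.

Now apply Lemma 4.2 again, with $A_c$ the set of $c$-th coordinates of those $c$-segments that contain a seed. In each bundle, make its defining seed the parent of its other seeds of the same color, and discard isolated nodes. This forest has $o(T)$ roots. The lemma shows that at least $(1-2\xi-o(1))T$ segments contain a seed, so at most $3\xi T$ do not.

Fix one seed in each segment that has one. For each type, at least $\lceil(1/2-4\xi)T\rceil$ turns $v$ have a fixed seed $u$ on their incoming segment and a fixed seed $w$ on their outgoing segment. Over all such turns, the paths from $u$ through $v$ to $w$ are edge-disjoint. Their total length is at most $(y_1+y_2)n$, so for one of the two types it is at most $1.01pn$. The triples $(u,v,w)$ of that type share no points. This contradicts Lemma 4.4 and proves the claim.

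**Putting it all together.** Using Step 3 when $T\ge1.8p^2n$, and (5) otherwise, we get $\sigma\lesssim(1-\xi^2)T+1.8\,\xi^2p^2n$. For small $p$, (6) therefore implies
$$7X-R-(5-0.99\xi^2)\,T\le1.81\,\xi^2p^2n.$$
Substituting $X\ge(2p-2p^2-2p^3)n-U$ proves (1). ∎

## 5 Submodular Objectives

We now prove Lemma 3.3. Fix $p$, $\gamma$, and $Z$ as in Theorem 4.1, with $1/p$ a power of two, and assume that $\Gamma$ satisfies its conclusion. Let $\varphi_j$ be the tests and $\omega_j$ their weights. Let $\Omega_c$ be the total weight of the tests involving color $c$, so that $\sum_c\Omega_c=2$. From here on, $c$ ranges over $\{0,1,2\}$.

We first remove the assumption on the proportions of the colors. For a constant $K$, set $K_c=K-\Omega_c/(2x_c)$. For a matching $M$ of $\Gamma$, write $s_c=y_c/x_c$ and $y=\sum_cy_c$. Then
$$\sum_cK_cx_cs_c^2=K(2y-1)-1+\sum_c\big[K_cx_c(s_c-1)^2-\Omega_c(s_c-1)\big].$$
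Choose $K$ so large that all $K_c$ are positive, the last sum is always at least $-\gamma/2$, and it is at least $1+\gamma$ whenever some $|y_c-x_c|>p^3$. By Theorem 4.1 and $Z\ge0$, *every* matching of $\Gamma$ satisfies
$$Z(M)+\sum_cK_cx_cs_c^2\ \ge\ \gamma/2+K(2y-1).\tag{7}$$

### 5.1 A Truncated Product

The penalty in (7) is a sum of products. A monotone objective can only absorb a penalty with bounded slopes, so we truncate these products.

**Lemma 5.1.** *For every $\alpha>0$, there are $t^*$ and a symmetric continuous function $\zeta$ on $\mathbb R_{\ge0}^2$, bilinear on each cell of a finite grid, such that:*

1. *$\zeta(a,b)=ab$ for $a,b\le1/p$;*
2. *the right derivative $\partial_1\zeta$ is nondecreasing in both arguments, and $0\le\partial_1\zeta(a,b)\le\min(t^*,\,b+\alpha a)$;*
3. *for $a,b\ge t^*$, the value $\zeta(a,b)$ depends only on $a+b$.*

*Proof.* Let $\zeta_t(a,b)=t(a+b)-t^2+(t-a)_+(t-b)_+$. This equals $ab$ on $[0,t]^2$. Its right derivative in $a$ is $\min(b,t)$ if $a<t$, and $t$ otherwise. Let $\zeta$ be the average of $\zeta_t$ over $t=2^j/p$ for $j=1,\dots,\lceil2/\alpha\rceil$, and let $t^*$ be the largest such $t$. The values $t\le a$ sum to at most $2a$, which gives the bound $b+\alpha a$. The other properties hold for each $\zeta_t$. ∎

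### 5.2 The Instance and Its Penalty

Take $n$ disjoint copies of $\Gamma$, and replace every edge by $q$ parallel edges. We write the resulting edges as triples $(i,e,a)\in[n]\times E(\Gamma)\times[q]$. Here $q\ge1/p$ is a power of two, to be chosen in Section 5.4. Fix a map $\mathrm{col}:[q]\to\{0,1,2\}$ under which $c$ has $x_cq$ preimages. Number the left vertices of $\Gamma$ by $[n]$.

A string $z\in[q]^n$ determines hidden colors $c_i=\mathrm{col}(z_i)$ and a *planted* perfect matching
$$P=\{(i,e,z_v):\ i\in[n],\ e\in E_{c_i},\ v\text{ is the left endpoint of }e\}.$$
Let $N=n^2=|P|$. For an edge set $S$, define the following statistics:

- $Y=|S|/N$ and $\rho=|S\cap P|/N$.
- For $e\in E_c$, $s_{ie}=|\{a:(i,e,a)\in S\}|/x_c$. The average of $s_{ie}$ over $e\in E_c$ is $s_{ic}$.
- $r_i$ is the number of edges of $S\cap P$ in copy $i$, divided by $nx_{c_i}$. Note that $r_i\le\min(s_{ic_i},1/p)$.
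- $d_{ic}=(r_i-\alpha)_+$ if $c=c_i$, and $d_{ic}=0$ otherwise.

The penalty is
$$Q(S)=\frac1n\sum_{i}\Big[\sum_j\frac{\omega_j}n\sum_{e\in\operatorname{dom}\varphi_j}\zeta\big(s_{ie},s_{i\varphi_j(e)}\big)+\sum_cK_cx_c\,\zeta\big(s_{ic}-d_{ic},\,s_{ic}+d_{ic}\big)\Big].$$
Let $\bar Q$ be the same expression with all $d_{ic}$ replaced by $0$. It does not depend on $z$.

For $o=(i,e,a)$ with $e\in E_c$, define the affine function
$$\ell_o=\sum_{j\text{ involving }c}\frac{\omega_j}{x_c}\Big(s_{ie_j}+\alpha s_{ie}+\frac\alpha p\Big)+2K_c\Big((1+\alpha)s_{ic}+\frac{3\alpha}p\Big),$$
where $e_j$ is the edge that $\varphi_j$ pairs with $e$.

**Lemma 5.2.** *$Q$ is monotone and supermodular. For $o\in P\setminus S$, it satisfies $N\,Q(o\mid S)\le\ell_o(S\setminus P)$.*

*Proof.* By Lemma 5.1, every term not involving $r_i$ is monotone and supermodular. Consider $\zeta(s-d,s+d)$ with $s=s_{ic_i}$ and $d=d_{ic_i}$, as a function of $s-r_i$ and $r_i$. Both of its arguments are nondecreasing in these two variables.

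Its right derivative in $s-r_i$ is $\partial_1\zeta+\partial_2\zeta$. Its right derivative in $r_i$ is $2\partial_2\zeta$. For $r_i\ge\alpha$ this is immediate. For $r_i<\alpha$ it follows from symmetry, since the two arguments are equal. Both derivatives are nonnegative and nondecreasing, which proves the first claim.

Adding $o=(i,e,a)\in P$, of color $c=c_i$, raises $s_{ie}$ by $1/x_c$ and $r_i$ by $1/(nx_c)$. Throughout this change,
$$s_{ie}\le s_{ie}(S\setminus P)+\tfrac1p,\qquad s-d\le s_{ic}(S\setminus P)+\alpha,\qquad s+d\le s_{ic}(S\setminus P)+\tfrac2p.$$
Moreover, $s_{ie_j}$ counts no planted edges, because $e_j$ does not have color $c_i$. The second claim now follows from $\partial_1\zeta(a,b)\le b+\alpha a$ and symmetry. ∎

Let $\Lambda_{ic}$ be the average of $\ell_o$ over the edges of color $c$ in copy $i$. It does not depend on $z$. Set
$$\Lambda=\frac1N\sum_{o\in P}\ell_o=\frac1n\sum_i\Lambda_{ic_i}.$$
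Since $\Omega_c+2K_cx_c=2Kx_c$, we have
$$\sum_cx_c\Lambda_{ic}\le2K(1+\alpha)\sum_cx_cs_{ic}+\frac{\alpha(2+6K)}p.$$
Let $\theta=\gamma/100$. We fix $\alpha$ so small that, for all $S$,
$$\frac1n\sum_i\sum_cx_c\Lambda_{ic}(S)\le(2K+\theta)\,Y(S)+\theta.\tag{8}$$

All marginals of $Q$, $\bar Q$, and $\Lambda$ lie in $[0,C/N]$ for a constant $C$ that is independent of $n$ and $q$. Define
$$B(S)=\frac1N\sum_{o\in P\setminus S}\min\big(C,\ \ell_o(S\setminus P)\big).$$
The term for $o$ is the indicator of $o\notin S$ times a nonnegative monotone submodular function of $S\setminus P$. Hence $B$ is submodular. By Lemma 5.2, for $e\notin P$ and $o\in P$,
$$0\le B(e\mid S)\le\frac CN,\qquad Q(o\mid S)\le-B(o\mid S)\le\frac CN.\tag{9}$$
Furthermore,
$$0\le B(S)\le\min\big(C(1-\rho),\ \Lambda(S\setminus P)\big).\tag{10}$$

### 5.3 The Objective

Choose nonnegative, nondecreasing, piecewise polynomial $C^2$ functions $\psi$ on $\mathbb R_{\ge0}$ and $\chi$ on $\mathbb R$. We require that $\chi$ and the first two derivatives of both functions are bounded, and that
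$$
\begin{aligned}
&\psi(w)=(K+\theta/2)w^2+3\theta w\ \text{ for }w\le1,&&\psi'(w)\ge\min\big(C,(2K+\theta)w+3\theta\big),\\
&\chi(t)=0\ \text{ for }t\le0,&&\chi(t)\ge\min(C,\,t-\theta).
\end{aligned}
$$
For small constants $\eta,\epsilon>0$, set
$$\rho_0=\min(\rho,\epsilon),\qquad\rho_1=\rho-\rho_0,\qquad w=Y-\rho_1,$$
and define
$$
\begin{aligned}
D&=\Lambda(S\setminus P)-(2K+\theta)\,Y(S\setminus P)-2\theta,\\
h&=w+\eta\big(\psi(w)+\rho_0\,\chi(D)\big),\\
F&=(1-\rho_1)(1+\eta Q)-\eta\rho_1B.
\end{aligned}
$$
Finally, let $u=\mathrm e^{-h}F$ and $\bar u=\mathrm e^{-Y-\eta\psi(Y)}(1+\eta\bar Q)$. Our objectives are
$$f_z=1-\max(u,2\epsilon),\qquad\bar f=1-\max(\bar u,2\epsilon).$$
For $\eta=0$, this is a version of the usual hard instance for $1-1/\mathrm e$. The terms $B$ and $\chi$ preserve submodularity when the penalty is added.

**Lemma 5.3.** *If $\eta$ is sufficiently small, independently of $\epsilon$, $q$, and $n$, then $f_z$ is monotone and submodular.*

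*Proof.* Truncation from above preserves monotone submodularity, so it suffices to show that $u$ is nonincreasing and supermodular. Extend $Q$ and $B$ multilinearly to the unit cube, and extend $Y$, $\rho$, and $D$ affinely. The formulas above then define a continuous function $u$ on the cube.

A subscript $e$ denotes $N$ times the partial derivative in coordinate $e$. We show that each $u_e$ is nonpositive and nondecreasing in all other coordinates; integration then proves the claim. The bounds (9) and (10) carry over to the extensions, and $Q_{ee'}\ge0\ge B_{ee'}$ for $e\ne e'$.

Call a coordinate *special* if it belongs to $P$ and $\rho>\epsilon$, and *ordinary* otherwise. Suppose first that $\rho\ne\epsilon$. For distinct ordinary coordinates $e,e'$, we have $h_e=1+O(\eta)$ and $h_{ee'}=O(\eta)$, as well as
$$F\ge(1-\rho_1)(1-\eta C),\qquad F_e\le(1-\rho_1)\,\eta C,\qquad F_{ee'}\ge0.$$
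The implied constants depend only on $K$, $C$, $\psi$, and $\chi$. Thus $\mathrm e^hu_e=F_e-h_eF\le0$, and
$$\mathrm e^hu_{ee'}=(h_eh_{e'}-h_{ee'})F-h_eF_{e'}-h_{e'}F_e+F_{ee'}\ge(1-\rho_1)(1-O(\eta))\ge0.$$

The function $h$ does not depend on a special coordinate $o$. Therefore
$$\mathrm e^hu_o=F_o=-1-\eta Q-\eta B+\eta(1-\rho_1)Q_o-\eta\rho_1B_o\le-1+\eta C.$$
For an ordinary $e$ and another special $o'$, (9) gives
$$
\begin{aligned}
\mathrm e^hu_{oe}&\ge-h_eF_o-\eta(Q_e+B_e)\ge1-O(\eta)\ge0,\\
\mathrm e^hu_{oo'}&\ge-\eta(Q_o+B_o)-\eta(Q_{o'}+B_{o'})\ge0.
\end{aligned}
$$

It remains to cross the hyperplane $\rho=\epsilon$ from below. For $e\notin P$, the derivative $u_e$ is continuous there. For $o\in P$, the quantity $\mathrm e^hu_o$ jumps by
$$\eta\big[(\psi'(w)+\chi(D))(1+\eta Q)-B\big].$$
Since $w\ge Y(S\setminus P)$, our choice of $\psi$ and $\chi$ ensures that
$$\psi'(w)+\chi(D)\ge\min\big(C,\ (2K+\theta)w+2\theta+D\big)\ge\min\big(C,\Lambda(S\setminus P)\big)\ge B.$$
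So the jump is nonnegative. ∎

### 5.4 Putting It All Together

*Proof of Lemma 3.3.* Fix $\eta$ small enough for Lemma 5.3, with $\eta K\le1$, $\eta C\le1$, and $\eta C^2\le\gamma/5$. Let $\delta=\eta\gamma/48$, and fix $\epsilon\le\delta$ with $(2K+\theta)\epsilon\le\theta/2$. All constants may be taken rational, so the claim about evaluation is clear.

*Property 1.* We have $u(\emptyset)=1$ and $u(P)\le\epsilon(1+\eta C)\le2\epsilon$. Hence $f_z(\emptyset)=0$ and $f_z(P)=1-2\epsilon$. The rest is Lemma 5.3.

*Property 2.* On a matching, $Y\le1$ and all arguments of $\zeta$ in $\bar Q$ are at most $1/p$. Averaging (7) over the copies gives $\bar Q\ge\gamma/2+K(2Y-1)$. Since $\bar Q\le C$,
$$
\begin{aligned}
-\ln\bar u&\le Y+\eta(KY^2+4\theta)-\eta\bar Q+\eta^2C^2\\
&\le Y+\eta K(1-Y)^2-\eta\gamma/4\\
&\le1-\eta\gamma/4.
\end{aligned}
$$
Therefore $\bar f\le1-(1+\eta\gamma/4)/\mathrm e\le1-1/\mathrm e-4\delta$.

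*Property 3.* Fix $S$. For each pair $(i,c)$, use the check in which $\mu_v(a)$ indicates that $(i,e,a)\in S$, where $e$ is the color-$c$ edge at left vertex $v$. Its mean is $x_cs_{ic}/q$. The last check is $\mu_i(a)=\Lambda_{i,\mathrm{col}(a)}(S)/C'$, where the constant $C'=C'(q)$ bounds all the $\Lambda_{ic}$. If $z$ passes these checks, then, using (8),
$$\rho\le\frac Yq+\tau,\qquad r_i\le\frac{s_{ic_i}}q+\frac\tau p,\qquad\Lambda(S)\le(2K+\theta)Y+\theta+C'\tau.$$

Both $u$ and $\bar u$ are at most $\mathrm e^{1-Y}(1+Y)$. So there is a constant $Y_0=Y_0(\epsilon)$ such that $f_z(S)=\bar f(S)=1-2\epsilon$ whenever $Y\ge Y_0$. Assume that $Y<Y_0$. We choose $q$ large, and then $\tau$ small, so that the following three statements hold.

- We have $\rho\le\epsilon$, and so $\rho_1=0$.
- If $s_{ic_i}\le t^*+1/p$, then $r_i\le\alpha$ and $d_{ic_i}=0$. Otherwise $s_{ic_i}\pm d_{ic_i}\ge t^*$, and $d_{ic_i}$ has no effect by Lemma 5.1. Thus $Q=\bar Q$.
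- We have $D\le\Lambda(S)-(2K+\theta)(Y-\epsilon)-2\theta\le C'\tau-\theta/2\le0$, and so $\chi(D)=0$.

Together they give $u=\bar u$, as required. ∎

## 6 Discussion

The optimal ratio for submodular matching is strictly below $1-1/\mathrm e$. Our $\delta$ is extremely small, and we have not determined the optimal ratio.

Our objectives involve competition across localities, and this is necessary. Suppose that $f$ is a sum of monotone submodular functions, one per locality, as in the three models of Gölz and Procaccia. Then known tools give $1-1/\mathrm e-o(1)$: run continuous greedy over the assignment polytope (Călinescu et al. 2011), and round along cycles and maximal paths (Gandhi et al. 2006). At each locality, a rounding step changes at most one variable, or two in opposite directions. The multilinear extension is convex along such directions, so nothing is lost in expectation.

Our construction also uses parallel edges to hide the optimum. It therefore leaves open whether $1-1/\mathrm e$ is attainable in simple bipartite graphs, where each migrant has at most one placement per locality. The same question remains for coverage functions.

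---

# Appendix

## A Proofs of Lemmas 4.2–4.4

Any $s\le n$ distinct elements of $\mathbb Z_n^2$ all belong to $V$ with probability at most
$$\frac1{n(n-1)\cdots(n-s+1)}\le\min\big((\mathrm e/n)^s,\ (n-s)^{-s}\big).$$
We repeatedly use $\sum_jt^j/j!=\mathrm e^t$. In the first two proofs, we may assume that the $k$ intervals are maximal, and we write $k'=k+p^2n$.

### A.1 Proof of Lemma 4.2

We first coarsen $A_1$ and $A_2$. Let $b=\lceil L^3pn/k'\rceil$. A *block* is an interval of length $2b$ that starts at a multiple of $b$ in $\{0,\dots,n-1\}$. An interval of length $\ell$ is covered by at most $1+\ell/b$ blocks. Thus $A_1$ and $A_2$ are covered by at most $k+k'/L$ blocks in total. Since $k'\le2L^2pn$, the total length of these blocks is at most $4bk'\le\nu n$, where $\nu=8L^3p$.

Replace the two sets by these covers. This preserves the conditions on the forest and does not increase $r$, so it suffices to prove the bound for the covers. Over both coordinates there are at most $2\lceil n/b\rceil\le k'/p$ blocks. For a given $k$, the number of possible covers is therefore at most
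$$\sum_{j\le k+k'/L}\frac{(k'/p)^j}{j!}\le p^{-k-k'/L}\,\mathrm e^{k'}.$$

Fix a cover. Consider forests with $m$ non-roots, $r_0$ roots inside $A_1\times A_2$, and $r$ other roots. There are no isolated nodes, so $r+r_0\le m$. Once the roots are chosen and put in a canonical order, there are at most $4^{2m}$ shapes for the ordered forest. Given its parent, each non-root has at most $4L\nu n$ possible positions. The expected number of these forests within $V$ is at most
$$\frac{(\nu n)^{2r_0}}{r_0!}\cdot\frac{(2\nu n^2)^r}{r!}\cdot(64L\nu n)^m\Big(\frac{\mathrm e}n\Big)^{m+r+r_0}\le L^{O(m)}\,p^{m-r}\,\frac{(p^2n)^{r_0}}{r_0!}\,\frac{(p^2n)^r}{r!}.$$
Summing over the covers gives at most $L^{O(m)}\,p^{m-r-k-k'/L}\,\mathrm e^{3k'}$. This is at most $\exp(-p^2n)$ unless
$$(m-r-k-k'/L)\,\lambda\le O(m\log L)+4k'.$$
By a union bound over the $O(n^4)$ values of $(k,m,r,r_0)$, with probability tending to one every forest satisfies this inequality. The lemma follows because $\log L=o(\lambda)$. ∎

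### A.2 Proof of Lemma 4.3

For a given $k$, the number of choices of $A$ is at most
$$\binom nk^2\le\big(p^{-2k}\mathrm e^{p^2n}\big)^2\le\exp(4\lambda k').$$
Fix $A$ and $c$. There are at most $nL|A|^2$ possible positions in $\mathbb Z_n^2$ for a pair of the specified kind. For $2i\le|A|$, the expected number of families of $i$ disjoint pairs in $V$ is thus at most $\mu^i/i!$, where
$$\mu=\frac{nL|A|^2}{(n-|A|)^2}\le(1+O(p))\,Lp^2n.$$

Let $\nu=L^{-1/5}$, $i=\lceil\nu Lk'\rceil$, and $j=i+\lceil(1+\nu)\mu\rceil$. Then $j\le L(p^2n+o(k'))$. A family of $j$ disjoint pairs requires $2j\le|A|$, and it has at least $(j-i)^i/i!$ subfamilies of size $i$. By Markov's inequality, such a family exists with probability at most
$$(1+\nu)^{-i}\le\exp(-\nu^2Lk'/2).$$
Since $\nu^2L\ge\lambda^{6/5}$, this is at most $\exp(-5\lambda k')$ for small $p$. A union bound over $k$, $A$, and $c$ completes the proof. ∎

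### A.3 Proof of Lemma 4.4

Fix $T$ and $c$, and note that $0.89p^2n\le k\le2pn$. We count the possible configurations in $\mathbb Z_n^2$.

- The number of choices of $D_1,D_2$ is at most $\sum_{j\le2T/L}(2n)^j/j!\le p^{-6T/L}\exp(2p^3n)=\mathrm e^{o(k)}$.
- The coordinates $u_{\bar c}$ and $w_c$ form a $2k$-subset of the disjoint union of $D_1$ and $D_2$. This subset omits at most $10\xi T$ elements, so there are at most $\big(\mathrm e(1+2\xi)/(10\xi)\big)^{10\xi T}\le1.01^k$ choices.
- These coordinates can be paired in $k!=(k/\mathrm e)^k\,\mathrm e^{o(k)}$ ways.
- The middle points $v$ can be chosen in at most $n^{2k}$ ways.
- The $2k$ differences are positive integers with sum at most $1.01pn$. There are at most $(1.01\,\mathrm e\,pn/(2k))^{2k}$ choices for them.

These choices determine all $3k$ points, which lie in $V$ with probability at most $(n-3k)^{-3k}=n^{-3k}\mathrm e^{o(k)}$. The expected number of configurations is therefore at most
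$$\Big(1.01^3\cdot\frac{\mathrm e}4\cdot\frac{p^2n}k+o(1)\Big)^k\le0.8^k.$$
A union bound over $T$ and $c$ completes the proof. ∎

## B Proof of Theorem 3.2

We follow the method of Dobzinski and Vondrák (2012), which uses two known results.

**Lemma B.1** (Guruswami and Sudan 2000). *For every fixed prime power $q$ and $\nu>0$, there are polynomial-time encodings $\mathrm{Enc}:\{0,1\}^k\to[q]^n$, with $n$ polynomial in $k$, that have the following property. Given a word in $[q]^n$, one can list in polynomial time all messages whose encodings agree with it in at least a $1/q+\nu$ fraction of the positions.*

**Lemma B.2** (Valiant and Vazirani 1986). *Suppose that a randomized polynomial-time algorithm finds, with constant probability, the satisfying assignment of every formula that has exactly one. Then $\mathrm{NP}=\mathrm{RP}$.*

Take $q$ and $\tau$ from Lemma 3.3, and let $\nu=\tau/(2q)$. We first show that, given a check, one can compute in polynomial time a list that contains every message whose encoding fails it.

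Round the values of the functions $\mu_i$ down to multiples of $\tau/2$, and group the positions by their rounded function. There are a constant number of groups. Suppose that $z$ fails the check. Let $w_g$ be the fraction of positions in group $g$, and let $\phi_g$ be the largest relative frequency of a symbol of $z$ in that group. After rounding, the average at $z$ still exceeds its mean by at least $\tau/2$. Hence
$$\tau/2\le\sum_gw_g\,q\,(\phi_g-1/q).$$
So some word that is constant on each group agrees with $z$ in at least a $1/q+\nu$ fraction of the positions. There are a constant number of such words, and we apply Lemma B.1 to each.

Now let $\Phi$ be a formula on $k$ variables, where we may assume that $k$ is large. Sample the construction of Lemma 3.3 for the corresponding $n$. Consider the following program. On input $S$, it computes the lists for all $3n+1$ checks of $S$. If a listed message $a$ satisfies $\Phi$, it returns $f_{\mathrm{Enc}(a)}(S)$. Otherwise, it returns $\bar f(S)$.

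Suppose that $\Phi$ has exactly one satisfying assignment $a$, and let $z=\mathrm{Enc}(a)$. By Property 3 of Lemma 3.3, the program computes $f_z$ on every set. Run a $(1-1/\mathrm e-\delta)$-approximation algorithm on it. As in the proof of Theorem 3.1, with probability at least $\delta/2$ the output $M$ satisfies $f_z(M)\ne\bar f(M)$. In that case, $z$ fails one of the checks of $M$, so $a$ appears in one of their lists. By Lemma B.2, a polynomial running time would imply $\mathrm{NP}=\mathrm{RP}$. ∎
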